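\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\D}{\mathbb D}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\I}{\mathcal I}
\newcommand{\LL}{\mathcal L}
\newcommand{\EE}{\mathcal E}
\newcommand{\dd}{\mathbf d}
\newcommand{\eps}{\varepsilon}
\newcommand{\Image}{\operatorname{Image}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Dom}{\operatorname{Dom}}
\newcommand{\QED}{\hfill Q.E.D.\medskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title[The $L^p$ Hodge decomposition on path spaces]{It\^o maps and the range of the $L^p$ Hodge decomposition on path spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $M$ be a compact connected Riemannian manifold without boundary. Fix $x_0\in M$ and $T>0$, and give the space $C_{x_0}M$ of continuous paths $[0,T]\to M$ issuing from $x_0$ its Brownian motion measure $\mu$. Elworthy and Li \cite{EL00}, \cite{EL08} attach to almost every path $\sigma$ a Hilbert space $\mathcal H^q_\sigma$ of $q$-vectors. For $q=1$ this is the Bismut tangent space with its damped metric. Write $\LL^p_q$ for the space of $L^p$ sections of $(\mathcal H^q)^*$, and $\dd$ for exterior differentiation. We ask for which $1<p<\infty$ and $q\ge1$ there is a Hodge decomposition
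\begin{equation}\label{hodge}
\LL^p_q=\Image\dd\ \oplus\ \Image\dd^* .
\end{equation}
This will turn out to be equivalent to the boundedness in $L^p$ of $P_q$, the orthogonal projection of $\LL^2_q$ onto the closure of the differentials of smooth cylindrical forms.

\medskip

On flat Wiener space Shigekawa \cite{Sh} obtained the decomposition in all degrees, and Meyer's inequalities make it valid for every $1<p<\infty$. Fang and Franchi \cite{FF} transferred the flat theory to paths on compact Lie groups, using a flat connection. For a general manifold L\'eandre \cite{Le} constructed a stochastic de Rham theory, without a Hodge decomposition. In \cite{EL00} Elworthy and Li showed that suitable It\^o maps pull back $L^2$ one-forms continuously, and deduced a Hodge decomposition for $p=2$, $q=1$, with a possible harmonic summand. Elworthy and Yang \cite{EYa} proved that this summand vanishes. An $L^2$ decomposition for two-forms is announced in \cite{EL06}, where the pull back theorem in higher degrees is listed as unknown.

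\medskip

We treat all degrees and all exponents. The results are these.
\begin{enumerate}
\item[(a)] The It\^o map pulls back $\LL^p_q$ continuously. The $L^p$ de Rham complex is exact in positive degrees and its closed forms are complemented, for every $1<p<\infty$ (Theorems \ref{th:pull} and \ref{th:exact}).
\item[(b)] For every $M$, $T$ and $q\ge1$ there is $p_q\in(2,\infty]$ such that (\ref{hodge}) holds if and only if $p_q'<p<p_q$. A prime denotes the conjugate exponent. Moreover $p_q\to\infty$ as $T\to0$ (Theorem \ref{th:hodge}).
\item[(c)] The restriction on $p$ cannot be removed. Every compact connected four-manifold has a metric for which (\ref{hodge}) fails in all degrees $q\ge2$ as soon as
\begin{equation}\label{bad}
\sqrt{pp'}\ \ge\ 2+\frac{8}{\sqrt{1+T^2}-1}
\end{equation}
(Theorem \ref{th:fail}).
\end{enumerate}
So the full analogue of the flat theorem is false, and for $q\ge2$ the only exponent which works for all $M$ and $T$ is $p=2$. The example in (c) says nothing about one-forms. We do not determine $p_1$, nor whether $p_2$ is finite on every non-flat manifold.

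\medskip

We use the filtering out of redundant noise from \cite{EYo}, \cite{ELL}, \cite{EL00}. Filtering does not commute with $\dd$, and the error has the same order as $\dd$ itself. Our main estimate, Theorem \ref{th:basic}, says that the error is small in an equivalent metric which gives more weight to late times. To prove it we remove the redundant noise gradually, in the manner of Lindeberg's replacement method. The return to the original metric is a perturbation argument of the kind introduced by Meyers \cite{Me}; see \cite{AC} for Hodge projections near $p=2$ in finite dimensions. The failure in (c) comes from a curvature term in the exterior product.

\medskip

Repeated indices are summed. Stochastic differentials are written with an ordinary $d$, and identities hold almost surely.

\section{The It\^o map and $q$-forms}

{\bf A.} Embed $M$ isometrically in $\R^m$ and let $X(x)$ be the orthogonal projection onto $T_xM$. Let $B$ be the canonical Brownian motion on $\Omega=C_0([0,T];\R^m)$, with filtration $(\F_t)$. The solution of $dx_t=X(x_t)\circ dB_t$ starting at $x_0$ defines the It\^o map $\I:\Omega\to C_{x_0}M$, and has law $\mu$. Put
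$$X_t=X(x_t),\qquad X_t^\perp=1-X_t,\qquad b_t=\int_0^tX_r\,dB_r,\qquad \beta_t=B_t-b_t .$$
For $0\le\tau\le T$ let $E_\tau$ be conditional expectation with respect to
$$\G_\tau=\sigma\{x_t:t\le\tau\}\vee\sigma\{B_t-B_\tau:t\ge\tau\}.$$
Functions on $C_{x_0}M$ are identified with $\G_T$-measurable functions on $\Omega$. By the decomposition of noise \cite{EYo}, \cite[\S3A]{EL00}, the process $b|_{[0,\tau]}$ is $\G_\tau$-measurable. Given $\G_\tau$, the process $\beta|_{[0,\tau]}$ is centred Gaussian with independent increments of covariance $X_r^\perp dr$. Hence, on $[0,\tau]$, $E_\tau$ annihilates It\^o integrals against $\beta$. It passes inside those against $b$, becoming $E_r$ at time $r$.

Identify the dual of the Cameron--Martin space with $H=L^2([0,T];\R^m)$ and let $D=(D_s)$ be the Malliavin derivative, with Sobolev spaces $\D^{p,n}$. Consider the vector and matrix valued one-forms on $\Omega$
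$$\eta_t=DB_t,\qquad\psi_t=Dx_t,\qquad A_t=DX_t=\partial_cX(x_t)\psi^c_t ,$$
$$\theta_t=\int_0^t(X_r\,d\eta_r+A_r\,d\beta_r).$$
The matrix $A_t$ is symmetric and $X_tA_t=A_tX_t^\perp$. Let $W_t$ be damped parallel translation along $x$, and $W_{r,t}=W_tW_r^{-1}X_r$. This is bounded. The covariant It\^o equation for the derivative of $\I$, \cite[\S2B]{EL00}, reads
\begin{equation}\label{psi}
\psi_t=\int_0^tW_{r,t}\,d\theta_r,\qquad\hbox{so that}\qquad\bar\psi_t:=E_T\psi_t=\int_0^tW_{r,t}\,d\eta_r .
\end{equation}
Write the curvature operator of $M$, extended by zero in normal directions, as $\mathcal R(e_a\wedge e_b)=R^{ab}_{cd}\,e_c\wedge e_d$. On normal vectors the derivative of $X$ is the shape operator. Gauss's equation therefore gives the It\^o bracket
\begin{equation}\label{bracket}
d\theta^a_r\wedge d\theta^b_r=R^{ab}_{cd}(x_r)\,\psi^c_r\wedge\psi^d_r\,dr .
\end{equation}

\medskip

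{\bf B.} An element $v$ of $\wedge^qH$ has the form
\begin{equation}\label{kernel}
v=\int_{r_1<\dots<r_q}v_{a_1\dots a_q}(r_1,\dots,r_q)\,d\eta^{a_1}_{r_1}\wedge\dots\wedge d\eta^{a_q}_{r_q}.
\end{equation}
We call $r_1,\dots,r_q$ its \emph{legs}. Let $\iota^a_rv$ be the contraction obtained by extending the kernel antisymmetrically and fixing its first argument at $(r,a)$.

Choose an integer $k\ge1$ and set
$$\eps=\sqrt{T/k},\qquad\qquad w(t)=2^j\quad\hbox{for }\ jT/k\le t<(j+1)T/k,$$
with $w(T)=w(T-)$. Until \S\ref{s:hodge} all norms and adjoints refer to
$$|v|^2=\int_{r_1<\dots<r_q}w(r_1)^2\cdots w(r_q)^2\,|v(r_1,\dots,r_q)|^2\,dr .$$
These norms are equivalent to each other, and $k=1$ gives the usual one. We have $|\xi\wedge v|\le|\xi||v|$ for $\xi\in H$, and
\begin{equation}\label{weight}
\int_0^tw(r)^2dr\le2\eps^2w(t)^2,\qquad\int_0^Tw(r)^2|\iota_rv|^2dr=q|v|^2 .
\end{equation}
We write $\|\cdot\|_p$ for $L^p$ norms and $\|\cdot\|=\|\cdot\|_2$. Constants $C,c>0$ may depend on the embedded manifold, the degree, the exponent and an upper bound for $T$. They do \emph{not} depend on $k$ or $\tau$. In the estimates below, forms may take values in an auxiliary separable Hilbert space.

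Let $\pi_\tau$ be the orthogonal projection of $\wedge^qH$ which applies $X_r$ to each leg $r<\tau$. Put $d\eta^\tau_r=d\theta_r$ for $r<\tau$ and $d\eta^\tau_r=d\eta_r$ for $r\ge\tau$. For $\G_\tau$-measurable $v$ define $J_\tau v$ by replacing $\eta$ with $\eta^\tau$ in (\ref{kernel}), as an iterated It\^o integral conditionally on $\G_\tau$. Set
$$J=J_T,\qquad\qquad\EE=\pi_TE_T .$$

\begin{lemma}\label{le:J}
If $v$ is $\G_\tau$-measurable and $2\le s<\infty$ then
$$E_\tau J_\tau v=\pi_\tau v,\qquad\big(E_\tau|J_\tau v-\pi_\tau v|^s\big)^{1/s}\le C\eps|v| .$$
\end{lemma}

{\it Proof.} Write $|Y|_s=(E_\tau|Y|^s)^{1/s}$. For $t\le\tau$, formulae (\ref{psi}), (\ref{weight}) and the Burkholder--Davis--Gundy inequality give
$$|\psi_t|_s^2\le C\eps^2w(t)^2+C\int_0^t|\psi_r|_s^2\,dr .$$
As $w$ increases, Gronwall's lemma yields $|\psi_t|_s\le C\eps w(t)$. Let $v_r$ be obtained from $v$ by fixing its last leg at $r$, so that $|v|^2=\int w(r)^2|v_r|^2dr$. Then
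$$J_\tau v-\pi_\tau v=\int_0^T(J_\tau v_r-\pi_\tau v_r)\wedge\pi_\tau d\eta_r+\int_0^\tau J_\tau v_r\wedge A_r\,d\beta_r .$$
Use induction on $q$, for all $s$ at once. Both terms have conditional mean zero. Their squared norms $|\cdot|_s^2$ are at most $\int w^2|J_\tau v_r-\pi_\tau v_r|_s^2dr$ and $C\int_0^\tau|J_\tau v_r|_{2s}^2|\psi_r|_{2s}^2dr$ respectively, and each of these is at most $C\eps^2|v|^2$. \QED

{\bf C.} Because of (\ref{bracket}), $J$ is not multiplicative. It becomes so after a deformation of the exterior product.

\begin{lemma}\label{le:product}
There are unique bounded bilinear maps $\diamond:H\times\wedge^qH\to\wedge^{q+1}H$, $q\ge0$, depending on the path, such that
\begin{equation}\label{diamond}
\xi\diamond v=\xi\wedge v+\int_0^TR^{ab}_{cd}(x_r)\,\xi_a(r)\,\Lambda^c_r\Lambda^d_r\,\iota^b_rv\,dr,
\qquad\Lambda^a_tv:=\bar\psi^a_t\diamond v .
\end{equation}
They satisfy $|\xi\diamond v|\le C|\xi||v|$ and $|\Lambda^a_tv|\le C\eps w(t)|v|$. If $\xi$ vanishes after time $\tau$ then
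\begin{equation}\label{mult}
J_\tau\xi\wedge J_\tau v=J_\tau(\xi\diamond v).
\end{equation}
\end{lemma}

{\it Proof.} The case $q=0$ is clear. Assume the lemma in degree $q-1$. With $\xi=\bar\psi^a_t$, (\ref{diamond}) is a linear Volterra equation for $\Lambda_t$ in degree $q$. Its inhomogeneous term has norm at most $C\eps w(t)$. If the unknown has operator norm $y(r)$ at time $r$, then by (\ref{weight}) the integral term is bounded by
\begin{equation}\label{volterra}
C\int_0^ty(r)\,w(r)\,|\iota_rv|\,dr\le C\Big(\int_0^ty(r)^2dr\Big)^{1/2}|v| .
\end{equation}
So Picard iteration converges to a unique solution, of norm at most $C\eps w(t)$. Formula (\ref{diamond}) then defines $\xi\diamond v$ for every $\xi$, and the Cauchy--Schwarz inequality bounds it.

Next we claim that
$$J_\tau\xi\wedge J_\tau v=J_\tau(\xi\wedge v)+\int_0^\tau R^{ab}_{cd}(x_r)\,\xi_a(r)\,\psi^c_r\wedge\psi^d_r\wedge J_\tau\iota^b_rv\,dr .$$
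If $v$ is a product of increments of $\eta$ over disjoint intervals, then $J_\tau v$ is the corresponding product for $\eta^\tau$, and the claim is It\^o's product rule with (\ref{bracket}). Such $v$ are total, and Lemma \ref{le:J} gives the general case.

By induction $\psi^d_r\wedge J_\tau\iota^b_rv=J_\tau\Lambda^d_r\iota^b_rv$. Hence, if $N^c_rv=\psi^c_r\wedge J_\tau v-J_\tau\Lambda^c_rv$,
$$J_\tau\xi\wedge J_\tau v-J_\tau(\xi\diamond v)=\int_0^\tau R^{ab}_{cd}(x_r)\,\xi_a(r)\,N^c_r\Lambda^d_r\iota^b_rv\,dr .$$
Taking $\xi=\bar\psi^a_t$, $t\le\tau$, gives a homogeneous Volterra equation for $N$. Apply (\ref{volterra}) to its norm as an operator into conditional $L^2$. We get $N=0$, and so (\ref{mult}). \QED

By (\ref{diamond}), $\Lambda_t$ depends only on the path up to time $t$ and does not affect later legs. Also $\diamond$ preserves \emph{tangential} forms, meaning those in the range of $\pi_T$. In a parallel frame, $\bar\psi_t$ and the product of tangential forms are determined by the components of the curvature along the path.

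Recall from \cite{EL00}, \cite{EL08} that $\mathcal H^q_\sigma$ is the image of the conditional expectation of $\wedge^qT\I$ given $\I=\sigma$, with the quotient norm. Thus a cylindrical $q$-form $\phi$ restricts to an element of $(\mathcal H^q_\sigma)^*$ of norm $|E_T\I^*\phi|$, with $k=1$, and these restrictions are dense. Other conventions for exterior powers multiply this norm by a constant, which does not change $P_q$.

\begin{theorem}\label{th:pull}
The map $\phi\mapsto E_T\I^*\phi$ identifies $(\mathcal H^q)^*$ with $\pi_T\wedge^qH$, and exterior multiplication by one-forms with $\diamond$. For all $q$ and $1\le p<\infty$, cylindrical forms are dense in $\LL^p_q$, and $\I^*$ extends to the map $J:\LL^p_q\to L^p(\Omega;\wedge^qH)$. Moreover $\EE J=1$ and
$$\|\phi\|_p\le\|J\phi\|_p\le C\|\phi\|_p .$$
\end{theorem}

{\it Proof.} A cylindrical form is a finite sum of terms $f\,\dd x^{a_1}_{t_1}\wedge\dots\wedge\dd x^{a_q}_{t_q}$. By (\ref{mult}) such a term pulls back to $J(f\Lambda^{a_1}_{t_1}\cdots\Lambda^{a_q}_{t_q}1)$. In view of Lemma \ref{le:J}, it remains to see that the bounded sections $\Lambda^{a_1}_{t_1}\cdots\Lambda^{a_q}_{t_q}1$, with rational times, are total in each fibre $\pi_T\wedge^qH$. Now $\bar\psi_t-W_{s,t}\bar\psi_s=\int_s^tW_{r,t}\,d\eta_r$. For components of such forms, taken over disjoint intervals, $\diamond$ agrees with $\wedge$. Their products are total because step functions are dense in $L^2$. \QED

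From now on $\LL^p_q$ is the range of the contractive projection $\EE$ in $L^p(\Omega;\wedge^qH)$. On cylindrical forms $\dd J=J\dd$, and $\dd$ is closable on $\Omega$. So $\dd$ is closable on $\LL^2_q$. Call its closure $\bar\dd$.

\medskip

{\bf D.} Take a partition of $[0,T]$ into intervals on which $w$ is constant. For each interval $I$ choose one of $1$, $B^a(I)$, $\eta^a(I)$, where $B(I)$ and $\eta(I)$ denote increments, and multiply. Linear combinations of such products will be called \emph{elementary} forms. By the chaos expansion they are dense in $\D^{2,1}$ and in each $L^p$, $p<\infty$. They are stable under $\dd$ and $\dd^*$, and each product is an eigenvector of $\Delta=\dd\dd^*+\dd^*\dd$.

Let $L=D^*D$, and let $\mathsf w$ multiply kernels by $(\sum_iw(r_i)^2)^{1/2}$. The Weitzenb\"ock formula for a finite dimensional Gaussian measure gives $\Delta=L+\mathsf w^2$, as in \cite{Sh}. So on $\D^{2,1}$
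\begin{equation}\label{weitz}
\|\dd u\|^2+\|\dd^*u\|^2=\|Du\|^2+\|\mathsf wu\|^2=:[u]^2 .
\end{equation}
In positive degrees put $K_0=\dd^*\Delta^{-1}$ and $Q_0=\dd K_0$. In degree $0$ let $Q_0$ be the expectation. Then $Q_0$ is the orthogonal projection onto closed forms, $1-Q_0=K_0\dd$, and $[K_0u]\le\|u\|$.

\begin{lemma}\label{le:flat}
For $1<p<\infty$ both $Q_0$ and $K_0$ are bounded in $L^p$. The bound for $Q_0$ is independent of $k$.
\end{lemma}

{\it Proof.} We use the familiar heat martingale argument, c.f.\ \cite{BM}. For elementary $u,u'$,
\begin{align*}
|\langle(1-Q_0)u,u'\rangle|&=2\Big|\int_0^\infty\langle\dd e^{-t\Delta}u,\dd e^{-t\Delta}u'\rangle\,dt\Big|\\
&\le2(q+1)\int_0^\infty\E\,|De^{-tL}u|\,|De^{-tL}u'|\,dt .
\end{align*}
Let $y_t$ be the stationary finite dimensional Ornstein--Uhlenbeck process with generator $-L$. For $t\le t_0$, $(e^{-(t_0-t)L}u)(y_t)$ is a martingale whose quadratic variation has density $2|De^{-(t_0-t)L}u|^2(y_t)$. The inequalities of Cauchy--Schwarz, H\"older and Burkholder--Davis--Gundy bound the last integral, taken over $[0,t_0]$, by $C\|u\|_p\|u'\|_{p'}$. Let $t_0\to\infty$.

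The adjoint of $K_0$ is $\int_0^\infty e^{-t\Delta/2}\dd e^{-t\Delta/2}dt$. By Mehler's formula the integrand has norm $O(t^{-1/2}e^{-t/2})$ in $L^{p'}$. \QED

Our basic estimate is the following. It is proved in the next section.

\begin{theorem}\label{th:basic}
If $q\ge0$ and $u\in\D^{2,1}(\Omega;\wedge^qH)$ then $\EE u\in\Dom\bar\dd$, and
$$\|\bar\dd\,\EE u-\EE\,\dd u\|\le C\eps^{1/2}\,[u].$$
\end{theorem}

For $q=0$ the first assertion is the regularity of conditional expectations asked for in \cite{EL06}, \cite{EL07}.

\section{Gradual removal of the noise; proof of Theorem \ref{th:basic}}

{\bf A.} For $\G_\tau$-measurable $F$ write $\nabla F=E_\tau DF$. We quote from \cite[Theorem 6.1]{EL07} that if $F\in\D^{2,1}$ is a function of the path $x$, then $DF$ is the pull back of an element of $\LL^2_1$. So if $F$ depends only on $x|_{[0,\tau]}$, Lemma \ref{le:J} gives
\begin{equation}\label{chain}
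DF=J_\tau\nabla F,\qquad E_\tau|DF|^2\le C|\nabla F|^2 .
\end{equation}
This extends to Hilbert space valued $F$ by taking components. By the product rule it extends to polynomials in increments of $B$ after $\tau$ with such functions as coefficients.

Put $[v]_\tau^2=[v]^2+w(\tau)^2\|v\|^2$.

\begin{lemma}\label{le:mult}
Let $v\in\bigcap_p\D^{p,1}$ be a $\G_\tau$-measurable form, and let $f$ be a fixed smooth function on $M$. Then
$$[\Lambda^a_\tau v]_\tau\le C\eps w(\tau)[v]_\tau,\qquad[\pi_\tau v]_\tau+[f(x_\tau)v]_\tau\le C[v]_\tau .$$
\end{lemma}

{\it Proof.} Extend $W_t$ by parallel translation in the normal bundle. It becomes a bounded matrix with bounded inverse, and solves an equation
$$dW_t=\Gamma_a(x_t)W_t\,db^a_t+\Gamma_0(x_t)W_t\,dt$$
with smooth coefficients. Apply $D_s$ and then $E_T$. Since $\nabla_sx_t=W_{s,t}$, we see that for $t\ge s$ the process $\nabla_sW_t$ solves the same linear equation, with bounded initial value and bounded adapted forcing terms. So $W_t^{-1}\nabla_sW_t$ is a bounded process plus the It\^o integral from time $s$ of a bounded process. Therefore $Y_s=1+\sup_t|\nabla_sW_t|$ satisfies $\E\{\exp(cY_s^2)\,|\,\F_s\}\le2$.

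Combine the entropy inequality with Gross's logarithmic Sobolev inequality \cite{Gr} for the increments of $B$ after $s$, applied to $|v|$. This gives
$$\|Y_sv\|^2\le C\|v\|^2+C\int_s^T\|D_rv\|^2dr .$$
By (\ref{weight}) and Fubini's theorem,
\begin{equation}\label{lsi}
\int_0^\tau w(s)^2\|Y_sv\|^2ds\le C\eps^2[v]_\tau^2 .
\end{equation}

Now differentiate the Picard iteration for $\Lambda_t$. The derivatives $\nabla_s$ of $W_{r,t}$ and $R(x_r)$ are bounded by $CY_s$. So induction on the degree and (\ref{volterra}) show that $\nabla_s\Lambda_\tau$ has operator norm at most $C\eps w(\tau)Y_s$. It vanishes for $s>\tau$. As $v$ is $\G_\tau$-measurable, (\ref{chain}) and (\ref{lsi}) give
$$\|(D\Lambda_\tau)v\|\le C\|(\nabla\Lambda_\tau)v\|\le C\eps^2w(\tau)[v]_\tau .$$
The terms $\Lambda_\tau Dv$ and $w(\tau)\Lambda_\tau v$ are bounded by Lemma \ref{le:product}. So is $\mathsf w\Lambda_\tau v$, because legs after $\tau$ are unaffected and earlier legs have weight at most $w(\tau)$. The operators $\pi_\tau$ and $f(x_\tau)$ are bounded together with their derivatives $\nabla_s$, and the same argument applies to them. \QED

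Set $\bar A_\tau=\partial_cX(x_\tau)\Lambda^c_\tau$. For $v$ as in the lemma, with values in $\R^m$,
\begin{equation}\label{Abar}
E_\tau(A_\tau\wedge J_\tau v)=\pi_\tau\bar A_\tau v,\qquad[\bar A_\tau v]_\tau\le C\eps w(\tau)[v]_\tau .
\end{equation}

\medskip

{\bf B.} Let $dB^\tau_r=db_r$ for $r<\tau$ and $dB^\tau_r=dB_r$ for $r\ge\tau$. For an elementary form $u$, let $u^\tau$ be obtained by replacing $(B,\eta)$ with $(B^\tau,\eta^\tau)$. The intervals in each product are disjoint, so
$$u^\tau=J_\tau E_\tau u,\qquad\qquad\|u^\tau\|\le C\|u\| .$$
Differentiating the definition of $b$, and then applying $\dd$ again, we find
\begin{equation}\label{structure}
\dd b_t=\theta_t+\int_0^tA_r\,db_r,\qquad\dd\theta_t=\int_0^tA_r\wedge d\theta_r+\int_0^tA_r\wedge A_r\,db_r .
\end{equation}

We also need a form of the It\^o isometry. Let $I=[t',t'']$, and regard the increments of $B$ outside $I$ as constants. Suppose that $z$ is a constant form with no leg in $I$. Suppose that $y_r$ and $y'_r$ are adapted $\R^m$-valued forms with no leg in $(r,t'')$. Then
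\begin{equation}\label{isometry}
\Big\|z+\int_IdB_r\cdot y_r+\int_Id\eta_r\wedge y'_r\Big\|^2=\|z\|^2+\int_I\big(\|y_r\|^2+w(r)^2\|y'_r\|^2\big)dr .
\end{equation}
Only the orthogonality of the two integrals needs comment. The part of the first whose last leg in $I$ is at $r$ is an It\^o integral over $[r,t'']$, and so is orthogonal to $y'_r$.

\begin{lemma}\label{le:scalar}
Let $g$ be an elementary function with values in a Hilbert space, and let $\Psi_\tau=X_\tau^\perp E_\tau D_\tau g$. Then
$$\sup_\tau\|DE_\tau g\|^2+\int_0^T[\Psi_\tau]_\tau^2\,d\tau\le C\|Dg\|^2,\qquad\int_0^T\|\Psi_\tau\|^2d\tau\le\|g\|^2 .$$
\end{lemma}

{\it Proof.} For $\tau$ in an interval $I=[t',t'']$ of the partition we have $E_\tau g=g_0+B^\tau(I)\cdot\Phi$. Here $g_0$ and $\Phi=E_\tau D_\tau g$ depend neither on $\tau\in I$ nor on the increments in $I$. Thus $\frac d{d\tau}\|E_\tau g\|^2=-\|\Psi_\tau\|^2$, which gives the second inequality. By (\ref{structure}) and $X_rA_r=A_rX_r^\perp$,
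\begin{align*}
\nabla E_\tau g=\nabla g_0&+\int_{t'}^\tau dB_r\cdot(X_r\nabla\Phi+\bar A_r\Psi_r)+\int_{t'}^\tau d\eta_r\cdot X_r\Phi\\
&+\int_\tau^{t''}dB_r\cdot\nabla\Phi+\int_\tau^{t''}d\eta_r\cdot\Phi .
\end{align*}
So $e(\tau)=\|\nabla E_\tau g\|^2$ is absolutely continuous. By (\ref{isometry}), with everything evaluated at $\tau$,
$$e'=2\langle\nabla\Phi,\bar A\Psi\rangle+\|\bar A\Psi\|^2-\|X^\perp\nabla\Phi\|^2-w^2\|\Psi\|^2 .$$
Integrate the first term by parts on $\Omega$. From (\ref{weitz}) and (\ref{Abar}),
$$\langle\nabla\Phi,\bar A\Psi\rangle=\langle\Phi,\dd^*(\bar A\Psi)\rangle\le C\eps w\|\Phi\|\,[\Psi]_\tau .$$
Also $X^\perp\nabla\Phi=\nabla\Psi+\bar A\Phi$, and $\|\bar A\Phi\|+\|\bar A\Psi\|\le C\eps w\|\Phi\|$. Finally $\|\nabla\Psi\|\ge c\|D\Psi\|$ by (\ref{chain}). Hence
$$e'\le-c\,[\Psi]_\tau^2+C\eps^2w^2\|D_\tau g\|^2 .$$
Integrate, and use $e(0)=\|Dg\|^2$ and (\ref{chain}). \QED

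{\bf C.} \underline{Completion of the proof of Theorem \ref{th:basic}.} Since $\bar\dd$ is closed we may take $u$ elementary. The process $b_t-x_t+x_0$ is the time integral of a smooth function of $x_t$. By (\ref{structure}) and $X_rA_rX_r=0$ we have $\theta_t=\int_0^tX_r\,d(\dd b_r)$. Taking Riemann sums, $b_t$ and then $\theta_t$ are limits in every $\D^{p,n}$ of pull backs of cylindrical forms. So is $u^T=J\EE u$. Thus $\EE u\in\Dom\bar\dd$ and $\bar\dd\EE u=E_T\dd u^T$. Set
$$\rho_\tau(u)=E_\tau\big(\dd(u^\tau)-(\dd u)^\tau\big).$$
Then $\rho_0(u)=0$, and we have to estimate $\rho_T(u)$.

For $\tau$ in an interval $I=[t',t'']$ of the partition write
$$u=u_0+B^a(I)F_a+\eta^a(I)\wedge G_a .$$
The elementary forms $u_0$, $F=D_\tau u$ and $G=\iota_\tau u$ do not involve $I$. Their errors $\rho(u_0)$, $\rho(F)$, $\rho(G)$ are therefore independent of $\tau\in I$. The product rule, (\ref{structure}) and (\ref{Abar}) give
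\begin{align*}
\rho_\tau(u)=\rho(u_0)&+\int_{t'}^\tau dB_r\cdot\big(X_r\rho(F)+U_r\big)-\int_{t'}^\tau d\eta_r\wedge\big(X_r\rho(G)+V_r\big)\\
&+\int_\tau^{t''}dB_r\cdot\rho(F)-\int_\tau^{t''}d\eta_r\wedge\rho(G),
\end{align*}
where, with $\Psi_r=X_r^\perp E_rF$,
$$U_r=X_r\pi_r\big(\bar A_r\Psi_r-\bar A_r^2E_rG\big),\qquad V_r=X_r\pi_r\bar A_rE_rG .$$
By (\ref{isometry}), again evaluating at $\tau$,
$$\frac d{d\tau}\|\rho_\tau(u)\|^2\le2\langle\rho(F),U\rangle+\|U\|^2+w^2\big(2\langle\rho(G),V\rangle+\|V\|^2\big).$$
Now $U=\pi_\tau E_\tau U$ and $E_\tau(\dd F)^\tau=\pi_\tau E_\tau\dd F$. So by (\ref{weitz})
$$\langle\rho(F),U\rangle=\langle\dd(F^\tau-F),U\rangle=\langle F^\tau-F,\dd^*U\rangle\le C\|F\|\,[U].$$
In the same way $\langle\rho(G),V\rangle\le C\|G\|\,[V]$. Lemma \ref{le:mult} gives
$$[U]_\tau\le C\eps w\big([\Psi]_\tau+w[E_\tau G]_\tau\big),\qquad[V]_\tau\le C\eps w[E_\tau G]_\tau .$$
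Lemma \ref{le:scalar}, applied to $G$ as a Hilbert space valued function, gives $[E_\tau G]_\tau\le C[G]_\tau$. Altogether
$$\frac d{d\tau}\|\rho_\tau(u)\|^2\le C\eps\big(w(\tau)^2\|D_\tau u\|^2+w(\tau)^2[\iota_\tau u]_\tau^2+[\Psi_\tau]_\tau^2\big).$$

Integrate over $[0,T]$. The first term in the bracket contributes $\|Du\|^2$. The second contributes at most $(q+1)[u]^2$, by (\ref{weight}) and the identity $\int w^4|\iota_\tau u|^2d\tau=|\mathsf wu|^2$. The third contributes at most $C[u]^2$, by the first inequality of Lemma \ref{le:scalar} for $u$ and the second for $\mathsf wu$. Thus $\|\rho_T(u)\|^2\le C\eps[u]^2$. \QED

\section{Exterior differentiation in $L^p$}

{\bf A.} For $q\ge1$ let $Z_q$ be the closure of $\Image\bar\dd$ in $\LL^2_q$, and let $Z_0$ be the constants. Then $Z_q\subset\Ker\bar\dd$, and $Z_q$ does not depend on $k$. Let $P^w$ be the orthogonal projection onto $Z_q$ for the weighted norm, and put
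$$\Pi=\EE Q_0J .$$
By Theorem \ref{th:pull} and Lemma \ref{le:flat}, $\Pi$ is bounded on each $\LL^p_q$, $1<p<\infty$, uniformly in $k$.

\begin{proposition}\label{pr:proj}
Let $q\ge0$ and $2\le p<\infty$. There is $\eps_0>0$, depending only on $M,p,q$ and an upper bound for $T$, such that for $\eps\le\eps_0$ and $p'\le r\le p$:
\begin{enumerate}
\item[(i)] $\Pi^n$ converges geometrically, in the operator norm of $\LL^r_q$, to a projection $Q$, and $Q\LL^2_q=Z_q$;
\item[(ii)] $P^w$ is bounded on $\LL^r_q$.
\end{enumerate}
\end{proposition}

{\it Proof.} For $q=0$ all these operators are the expectation, so let $q\ge1$. We first work in $L^2$. Since $J$ sends $Z_q$ to closed forms, $\Pi P^w=P^w$. Theorem \ref{th:basic} with $u=K_0J\phi$ shows that $\Pi\phi$ is within $C\eps^{1/2}\|\phi\|$ of $Z_q$. That is,
$$\|(1-P^w)\Pi\|\le C\eps^{1/2}.$$
By Lemma \ref{le:J}, $\Pi$ is within $C\eps$ of the self-adjoint operator $\EE Q_0$ on $\LL^2_q$. So $\|\Pi-P^w\|=\|\Pi(1-P^w)\|\le C\eps^{1/2}$ as well. For $n\ge1$,
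$$\Pi^{n+1}-\Pi^n=(\Pi-1)\big((1-P^w)\Pi\big)^n .$$
This has norm at most $(C\eps^{1/2})^n$ in $L^2$. The left side has norm at most $C^n$ in $L^{3p}$ and in $L^{(3p)'}$. For small $\eps$ the Riesz--Thorin theorem bounds it by $2^{-n}$ in $L^r$, $(2p)'\le r\le2p$. So $\Pi^n$ converges in these spaces to a projection $Q$ of norm at most $C$. In $L^2$ we have $QP^w=P^w$, $P^wQ=Q$ and $\|Q-P^w\|\le C\eps^{1/2}$. This proves (i).

Interpolating again, $Q-Q^*$ has norm at most $1/2$ in $L^r$, $p'\le r\le p$, when $\eps$ is small. Since $P^wQ^*=P^w$, we have the Kerzman--Stein identity \cite{KS}
$$P^w(1+Q-Q^*)=Q,$$
and (ii) follows from the Neumann series. \QED

{\bf B.} For $1<p<\infty$ define $\dd_p$ as follows. If $\phi\in\LL^p_q$ and $\phi'\in\LL^p_{q+1}$, then $\dd_p\phi=\phi'$ means that $\dd J\phi=J\phi'$ in the sense of distributions on $\Omega$. This is a closed operator which extends $\dd$ on cylindrical forms, and $\dd_p\dd_p=0$. It does not depend on $k$.

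\begin{theorem}\label{th:exact}
Let $q\ge1$ and $1<p<\infty$. In $\LL^p_q$ we have $\Ker\dd_p=\Image\dd_p$, and this subspace is complemented. It equals $Z_q\cap\LL^p_q$ if $p\ge2$, and the closure of $Z_q$ if $p\le2$. Moreover $\dd_2=\bar\dd$.
\end{theorem}

{\it Proof.} Choose $k$ so that Proposition \ref{pr:proj} applies to $\max(p,p')$ in degrees $q-1$ and $q$. If $\dd_p\phi=0$ then testing against elementary forms gives $Q_0J\phi=J\phi$. So $\Pi\phi=\phi$, and $\Ker\dd_p\subset Q\LL^p_q$. The operator
$$K=\sum_{n\ge0}(\Pi^n-Q)\,\EE K_0J$$
from $q$-forms to $(q-1)$-forms is bounded in $L^2$ and in $L^p$. For $v\in\Dom\bar\dd$ we have $\EE K_0J\bar\dd v=(1-\Pi)v$, and hence $K\bar\dd v=v-Qv$. As $Qv\in\Ker\bar\dd$ and $\bar\dd$ is closed, it follows that $\bar\dd K=1$ on $Z_q$. By density $\dd_pKQ=Q$ on $\LL^p_q$. Therefore
$$Q\LL^p_q\subset\Image\dd_p\subset\Ker\dd_p\subset Q\LL^p_q ,$$
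which proves all but the last statement.

We have also shown that $\Ker\dd_2=Z_q=\Image\bar\dd$ in every positive degree. In degree $0$, $\Ker\dd_2=Z_0$. If $\phi\in\Dom\dd_2$, choose $v$ with $\bar\dd v=\dd_2\phi$. Then $\phi-v\in\Ker\dd_2\subset\Dom\bar\dd$, so $\phi\in\Dom\bar\dd$. \QED

\section{The Hodge decomposition theorem}\label{s:hodge}

We return to the metric of Elworthy and Li, which is the case $w\equiv1$. Let $\dd_p^*$ be the adjoint of $\dd_{p'}$ in this metric. We shall use \v Sne\u\i berg's theorem \cite{Sn}, \cite{KM}: if an operator is bounded on both spaces of a Banach couple, then the set of $0<s<1$ for which it is invertible on the complex interpolation space of index $s$ is open. The spaces $\LL^p_q$ form a complex interpolation scale, since they are the ranges of the single projection $\EE$.

\begin{theorem}\label{th:hodge}
Let $M$ be any compact Riemannian manifold, $T>0$ and $q\ge1$. There is $p_q\in(2,\infty]$ such that, for $1<p<\infty$, the following are equivalent:
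\begin{enumerate}
\item[(i)] $\LL^p_q=\Image\dd_p\oplus\Image\dd_p^*$, a direct sum of closed subspaces;
\item[(ii)] $P_q$ is bounded in $L^p$;
\item[(iii)] $p_q'<p<p_q$.
\end{enumerate}
For fixed $M$ and $q$, $p_q\to\infty$ as $T\to0$.
\end{theorem}

{\it Proof.} By Theorem \ref{th:exact} and the closed range theorem, both subspaces in (i) are closed, and $\Image\dd_p^*$ is the annihilator of $\Image\dd_{p'}$ in degree $q$. Taking annihilators, (i) holds for $p$ if and only if it holds for $p'$. The same is true of (ii). For $p\ge2$ the two subspaces are $Z_q\cap\LL^p_q$ and $Z_q^\perp\cap\LL^p_q$. So (i) says that $P=P_q$ maps $\LL^p_q$ into itself, which is (ii) by the closed graph theorem.

By interpolation, the exponents satisfying (ii) form an interval which contains $2$ and is stable under conjugation. We show that it is open. Suppose that (ii) holds for some $p\ge2$. By Proposition \ref{pr:proj}, choose $k$ so that $P^w$ is bounded in $L^r$ for $(2p)'\le r\le2p$. Let $\mathsf m$ multiply kernels by $w(r_1)^2\cdots w(r_q)^2$. It is invertible in every $L^r$, and the weighted inner product is $\langle\mathsf m\,\cdot,\cdot\rangle$. Since $P$ and $P^w$ have the same range,
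$$P^w\mathsf m^{-1}P=P^w\mathsf m^{-1},\qquad P\,\mathsf mP^w=P\,\mathsf m .$$
It follows that $\Xi=P^w\mathsf m^{-1}P^w+1-P^w$ has the inverse $P\,\mathsf mP^w+1-P^w$, both on $\LL^2_q$ and on $\LL^p_q$, and that $\Xi P=P^w\mathsf m^{-1}$. By \v Sne\u\i berg's theorem $\Xi$ is invertible on $\LL^r_q$ for some $r>p$. As $\LL^r_q\subset\LL^2_q$ the inverses agree, so $P=\Xi^{-1}P^w\mathsf m^{-1}$ is bounded in $L^r$.

For the last statement take $k=1$, so that $\eps=\sqrt T$, in Proposition \ref{pr:proj}(ii). \QED

\underline{Remark:} The first paragraph of this proof applies equally to the weighted metrics. So for any given $M$, $T$, $q$ and $1<p<\infty$, the decomposition holds in the equivalent metric defined by $w$ once $k$ is large enough.

\section{Failure of the decomposition for $q\ge2$}

{\bf A.} In $\R^4$ let
$$\omega_1=\frac{e_1\wedge e_3-e_2\wedge e_4}{\sqrt2},\qquad\omega_2=\frac{e_1\wedge e_4+e_2\wedge e_3}{\sqrt2},$$
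\begin{equation}\label{curv}
\mathcal R_0=2\sqrt2\,(\omega_1\otimes\omega_1-\omega_2\otimes\omega_2).
\end{equation}
Since $\omega_1\wedge\omega_1=\omega_2\wedge\omega_2$, the operator $\mathcal R_0$ satisfies the Bianchi identity. So it is the curvature operator at the origin of some metric. By a partition of unity, any compact connected four-manifold $M$ has a metric with the following two properties:
\begin{enumerate}
\item[(1)] some open set, in which we place $x_0$, is isometric to the product of $\R/\mathbb Z$ with a Euclidean ball;
\item[(2)] at some point $y$ the curvature operator is $\mathcal R_0$ in a suitable orthonormal frame.
\end{enumerate}

\begin{theorem}\label{th:fail}
For such a metric let $T>0$ and $q\ge2$, and let $1<p<\infty$ satisfy (\ref{bad}). Then $P_q$ is unbounded in $L^p$. In particular $p_q<\infty$ for every $T$, and $p_q=2+O(T^{-1/2})$ as $T\to\infty$.
\end{theorem}

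We shall test $P_q$ on rapidly oscillating forms, carried by paths which wind many times round the flat circle and then visit $y$. Forms are now complex valued, pairings are bilinear, and a superscript $t$ denotes the transpose.

\medskip

{\bf B.} Put $t_1=T/2$. For a small $r_0>0$ let
$$\chi(\sigma)=\Big(r_0-\sup_{t\le t_1}\operatorname{dist}(\sigma_t,x_0)\Big)^+,\qquad O=\{\chi>0\}.$$
Let $\vartheta$ be the circle coordinate near $x_0$, with $\vartheta(x_0)=0$. On $O$ put $g=\vartheta(\sigma_{t_1})/\sqrt{t_1}$. For a real tangential covector $\xi$ consider the operators
$$\Sigma v=\Big(\frac{\dd g}p+i\xi\Big)\diamond v,\qquad\Sigma'v=\Big(\frac{\dd g}{p'}-i\xi\Big)\diamond v .$$

\begin{lemma}\label{le:symbol}
Suppose that $p>2$ and that $P_q$ has norm $N<\infty$ in $L^p$. Then at almost every $\sigma\in O$,
\begin{equation}\label{symbol}
|\Sigma v|\le N\,|\Sigma v-(\Sigma')^tv'|
\end{equation}
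for all real tangential $\xi$ and all tangential $v$, $v'$ of degrees $q-1$ and $q+1$.
\end{lemma}

{\it Proof.} For $\lambda\in t_1^{-1/2}\mathbb N$ define $\Theta_\lambda$ on $O$ by rotating $\sigma_t$ round the circle through $\lambda t/\sqrt{t_1}$ for $t\le t_1$. The rotation at $t_1$ is the identity, and we leave the rest of the path unchanged. This map preserves parallel frames and the curvature along the path. By (\ref{diamond}) and Theorem \ref{th:pull}, $\Theta_\lambda^*$ is thus a fibrewise isometry on forms. By the Cameron--Martin theorem,
$$\int_{\Theta_\lambda O}F\,d\mu=\int_O(F\circ\Theta_\lambda)\,\varrho_\lambda\,d\mu,\qquad\varrho_\lambda=e^{-\lambda g-\lambda^2/2}.$$

Take a real cylindrical function $\varphi$, put $\xi=\dd\varphi$, and let $v$ be a cylindrical $(q-1)$-form. Define $\phi_\lambda$, vanishing off $\Theta_\lambda O$, by
$$\Theta_\lambda^*\phi_\lambda=\lambda^{-1}\varrho_\lambda^{-1/p}e^{i\lambda\varphi}\chi v .$$
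This is a cylindrical form multiplied by the cut-off $\chi\circ\Theta_\lambda^{-1}$. Approximate the supremum in $\chi$ by maxima over finitely many times. This shows that the cut-off, like $\chi$ itself, lies in $\Dom\bar\dd$, with a derivative which is bounded independently of $\lambda$. The derivative vanishes almost everywhere on the set where the cut-off is zero. Therefore
$$\Theta_\lambda^*\bar\dd\phi_\lambda=\varrho_\lambda^{-1/p}e^{i\lambda\varphi}\big(\chi\Sigma v+o(1)\big)$$
uniformly on $O$ as $\lambda\to\infty$, and $\|\bar\dd\phi_\lambda\|_p\to\|\chi\Sigma v\|_p$.

The projection $P_q$ fixes $\bar\dd\phi_\lambda$ and has norm $N$ in $L^{p'}$. Since $p'<2$, differentials of cylindrical forms are dense in $P_q\LL^{p'}_q$. So there are such differentials $\alpha_\lambda$ with
$$\|\alpha_\lambda\|_{p'}\le N,\qquad|\langle\bar\dd\phi_\lambda,\alpha_\lambda\rangle|\ge\|\bar\dd\phi_\lambda\|_p-\lambda^{-1}.$$
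The forms $z_\lambda=\varrho_\lambda^{1/p'}e^{i\lambda\varphi}\Theta_\lambda^*\alpha_\lambda$ agree on $O$ with cylindrical forms. They have norm at most $N$ in $L^{p'}(O)$, and $\dd z_\lambda=-\lambda\Sigma'z_\lambda$ there. Pass to a subsequence converging weakly to some $z$. Changing variables in the last inequality gives
$$\|\chi\Sigma v\|_p\le|\langle\chi\Sigma v,z\rangle| .$$
Now $\chi z_\lambda/\lambda\to0$ in $L^{p'}$, while its exterior derivative tends weakly to $-\chi\Sigma'z$. The graph of $\dd_{p'}$ is weakly closed, so $\Sigma'z=0$ on $O$. Hence for every $v'\in\LL^p_{q+1}$,
$$\|\chi\Sigma v\|_p\le\big|\big\langle\chi(\Sigma v-(\Sigma')^tv'),z\big\rangle\big|\le N\big\|\chi(\Sigma v-(\Sigma')^tv')\big\|_p .$$
By density the inequality between the outer terms holds for all $v\in\LL^p_{q-1}$. Multiplying $v$ and $v'$ by indicator functions makes it pointwise. Finally let $\dd\varphi$, $v$ and $v'$ run through countable families which are dense in each fibre, and use the continuity of $\diamond$. \QED

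{\bf C.} \underline{Proof of Theorem \ref{th:fail}.} By duality we may take $p>2$. Suppose that $P_q$ is bounded in $L^p$. We first reduce (\ref{symbol}) to finite dimensions.

For small $\delta>0$, the paths in $O$ with $\operatorname{dist}(\sigma_{t_1+\delta},y)<\delta$ form a set of positive measure. Choose one at which (\ref{symbol}) holds. The group $SU(2)$ fixes $\omega_1,\omega_2$ and is transitive on the unit sphere. So there is a parallel orthonormal frame $e_1,\dots,e_4$ along $\sigma$, with $e_1(0)=\partial/\partial\vartheta$, in which the curvature operator is $\mathcal R_0+o(1)$ on some interval $I\subset[t_1+\delta,t_1+2\delta]$. Here $o(1)$ refers to $\delta\to0$. Put
$$f_j=t_1^{-1/2}1_{[0,t_1]}e_j,\qquad l_j=|I|^{-1/2}1_Ie_j,\qquad j=1,\dots,4 .$$
Choose also orthonormal tangential covectors $h_1,\dots,h_{q-2}$, supported in $[0,t_1]$ and orthogonal to the $f_j$.

We have $\dd g=f_1$. The curvature vanishes up to time $t_1$, so $f_j\diamond v=f_j\wedge v$. For $r\in I$ the components of $\bar\psi_r$ in our frame are $\sqrt{t_1}f_j+o(1)$. Thus (\ref{diamond}) and (\ref{curv}) give, with an error small in operator norm,
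$$l_1\diamond v=l_1\wedge v+T\,Sv+o(1)v,\qquad Sv=\omega_1\wedge\iota_{l_3}v-\omega_2\wedge\iota_{l_4}v .$$
Here $\omega_1,\omega_2$ are now formed from the $f_j$, and $\iota_l$ is the transpose of $l\wedge$. Take $\xi=\nu f_2+sl_1$, where $\nu=(pp')^{-1/2}$ and $s>0$, and let $\delta\to0$. We find that (\ref{symbol}) holds in the exterior algebra on the orthonormal generators $f_j,l_j,h_j$, with
\begin{align*}
\Sigma&=\zeta\wedge\ +\ isTS,&\zeta&=f_1/p+i\nu f_2+isl_1,\\
(\Sigma')^t&=\iota_{\zeta'}-isTS^t,&\zeta'&=f_1/p'-i\nu f_2-isl_1 .
\end{align*}

We now choose $s$ so that this is false. Let $\gamma=\langle\zeta,\zeta'\rangle=2\nu^2+s^2$, and
$$f=\frac{f_3+if_4}{\sqrt2},\qquad l=\frac{l_3-il_4}{\sqrt2},\qquad\omega=\frac{\omega_1+i\omega_2}{\sqrt2}=\frac{(f_1+if_2)\wedge f}{\sqrt2}.$$
Then $Sf=0$, $Sl=\omega$, $S^t\omega=l$, $S^t(\zeta\wedge l)=0$, and
$$S^t(\zeta\wedge f)=\frac{1/p+\nu}{\sqrt2}\,l,\qquad\iota_{\zeta'}\omega=\frac{1/p'+\nu}{\sqrt2}\,f .$$
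So $(\Sigma')^t\Sigma$ preserves the span of $f$ and $l$:
\begin{align*}
(\Sigma')^t\Sigma f&=\gamma f-isT\,\frac{1/p+\nu}{\sqrt2}\,l,\\
(\Sigma')^t\Sigma\,l&=isT\,\frac{1/p'+\nu}{\sqrt2}\,f+(\gamma+s^2T^2)\,l .
\end{align*}
Its determinant on this span is
$$(1+T^2)s^4-\Big(T^2\big(\tfrac\nu2-\nu^2\big)-4\nu^2\Big)s^2+4\nu^4 .$$
This vanishes for some $s>0$ if and only if
$$T^2\big(\tfrac\nu2-\nu^2\big)\ge4\nu^2\big(1+\sqrt{1+T^2}\big),$$
which is (\ref{bad}). For that $s$ take $v_0\ne0$ in the kernel, and set $v=v_0\wedge h_1\wedge\dots\wedge h_{q-2}$. Then $(\Sigma')^t\Sigma v=0$. Also $\Sigma v\ne0$, since $\iota_{l_1}\Sigma v=isv$. The anticommutator of $(\Sigma')^t$ with $l_1\wedge$ is $-is$. So $v'=(i/s)\,l_1\wedge\Sigma v$ satisfies $(\Sigma')^tv'=\Sigma v$, and this contradicts (\ref{symbol}).

The statements about $p_q$ follow because $\sqrt{pp'}$ tends to infinity with $p$, and $\sqrt{pp'}-2\sim(p-2)^2/4$ as $p\to2$. \QED

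\underline{Remark:} Replacing $\mathcal R_0$ by $\kappa\mathcal R_0$, $\kappa>0$, replaces $T$ by $\kappa T$ in this computation. So for every fixed $T$ and every $p\ne2$ there is a metric on $S^4$ for which (\ref{hodge}) fails in all degrees $q\ge2$.

\end{document}
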